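\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pn}{\mathbb P_n}
\newcommand{\FF}{\mathbb F}
\newcommand{\Ir}{\mathcal I}
\newcommand{\Kr}{\mathcal K}
\newcommand{\Fr}{\mathcal F}
\newcommand{\Sr}{\mathcal S}
\newcommand{\Er}{\mathcal E}
\newcommand{\Gr}{\mathcal G}
\newcommand{\SU}{\mathrm{SU}(n)}
\newcommand{\su}{\mathfrak{su}(n)}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\uex}{\overline{\operatorname{ex}}\,}
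\newcommand{\lex}{\underline{\operatorname{ex}}\,}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}

\title{Sum rules for surface groups via large deviations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A sum rule identifies a series built from recursion coefficients with a reversed Kullback--Leibler divergence plus a contribution of outlying spectrum. The oldest one, due to Szeg\H{o} and Verblunsky, is a statement about positive definite functions on $\mathbb Z$, and Austin has extended it to free groups. We prove a sum rule for the fundamental group of a closed orientable surface of any genus $g\geq2$. Its coefficient side is an explicit series of nonnegative terms made of Gram determinants. Its spectral side has the Killip--Simon form: a relative entropy, plus a strictly positive term for each non-tempered irreducible component. Both sides are the rate function of a large deviation principle, which we establish for the spectral state of a random flat $\SU$-connection under the Atiyah--Bott--Goldman measure. No independent coefficients are available in this model. They are replaced by a gluing theorem for large deviations along a curve of the surface.
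\end{abstract}

\section{Introduction}

\subsection{The Szeg\H{o}--Verblunsky theorem and groups}

Let $\mu$ be a probability measure on the unit circle $\T$, let $w$ be the density of its absolutely continuous part, and let $(\alpha_k)$ be its Verblunsky coefficients. The Szeg\H{o}--Verblunsky theorem states that
\begin{equation}\label{SV}
-\sum_{k\geq0}\log(1-|\alpha_k|^2)=-\int_0^{2\pi}\log w(\theta)\,\frac{d\theta}{2\pi}.
\end{equation}
The right side is a Kullback--Leibler divergence in which the reference measure comes first. On the real line, \citet{KS} found an identity with one more ingredient:
\begin{equation}\label{KSrule}
\sum_{k\geq1}\Big(\tfrac12b_k^2+a_k^2-1-\log a_k^2\Big)=\Kr(\mathrm{SC}\,|\,\mu)+\sum_j\Fr(\lambda_j).
\end{equation}
Here $a_k,b_k$ are the Jacobi coefficients, SC is the semicircle law, and the $\lambda_j$ are the atoms of $\mu$ outside $[-2,2]$.

\citet{GNR} explained the shape of \eqref{KSrule}. Each side is the rate function for the spectral measure of a random matrix. The divergence is the cost of an atypical vector, and $\Fr(\lambda)$ is the cost of an outlier. The corresponding proof of \eqref{SV} is in \citet{GR}. The method has since been applied to other potentials, see for instance \citet{BSZ} and \citet{GNR2}. In all these works, the coefficient side is read off an explicit joint density of the coefficients.

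By Herglotz's theorem, \eqref{SV} is a statement about positive definite functions on $\mathbb Z$, and the random matrix behind it is a random homomorphism from $\mathbb Z$ to the unitary group. One may ask which groups carry a sum rule. \citet{A1} proved several noncommutative Szeg\H{o} theorems, in which a Fuglede--Kadison determinant replaces the logarithmic integral. \citet{A2} then carried out the whole large deviation program for free groups. There the generators are independent Haar matrices, and there are again independent Verblunsky coefficients, as in \citet{KN}. Related large deviations for independent Gaussian matrices are studied by \citet{GHR}.

A relation between the generators destroys this structure. The basic example is the fundamental group of a closed surface. Its natural random representation is given by the symplectic volume on the moduli space of flat connections, which is the small area limit of two-dimensional Yang--Mills theory. For this model, even the large $n$ limit of the trace of a word is a recent result (\citealp{Magee}; \citealp{Dahl}).

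\subsection{The results in words: outline of the paper}

We prove that a surface group $\Gamma$ carries a sum rule
\[
\Ir(\ph)=\Kr(\tau\,|\,\ph)+\sum_j\Fr(\sigma_j)
\]
for positive definite functions $\ph$. The left side is computed by cutting the surface in two along a curve. It is an inclusion--exclusion between the Verblunsky series of the two pieces and the Szeg\H{o} integral of the curve. The right side does not see the cut. In it, $\tau$ is the regular character, and the $\sigma_j$ are the irreducible components of $\ph$ lying outside the support of the regular representation. We also prove that this functional governs the large deviations of a random flat connection observed from a fixed vector.

The main difficulty is that the two pieces must have exactly the same holonomy along the curve. This is a singular conditioning in $n^2-1$ dimensions, and we need its effect up to factors $e^{o(n)}$. We show that, to this precision, the law of a piece is insensitive to perturbations of its boundary holonomy which are small in Hilbert--Schmidt norm and moderate in trace norm. A finite dimensional Weyl--von Neumann theorem then allows us to match the two pieces as soon as their spectral measures along the curve nearly agree.

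The rest of this section fixes the setting. Section~\ref{sec:sum} states the sum rule, with no reference to randomness. Section~\ref{sec:main} states the large deviation theorems and deduces the sum rule from them. The proofs are in Section~\ref{sec:proofs}, except for three lemmas which are treated in two appendices.

Our framework is Austin's. The entropy defined by expected volumes, its formula for free groups, and its splitting into a determinant and an outlier cost are taken from \citet{A1,A2}; we recall the short arguments that we need. An inclusion--exclusion formula for amalgams at speed $n^2$, for approximate representations, is due to \citet{BDJ}. The main new steps are the gluing theorem (Proposition~\ref{glue}), the entropy formula (Proposition~\ref{entropy}) and the proof of Proposition~\ref{positive}.

\subsection{Positive definite functions and determinants}

Let $G$ be a finitely generated group, $C^*G$ its full $C^*$-algebra, $\lambda$ its regular representation and $LG$ its von Neumann algebra. All representations are unitary. The \emph{type} of a finite tuple $x=(x_j)_{j\in J}$ of vectors in a representation $\pi$ is the function
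\[
\ph_x^\pi(\gamma)=\big(\langle x_i,\pi(\gamma)x_j\rangle\big)_{i,j\in J},\qquad\gamma\in G.
\]
We also regard it as the positive functional $b\mapsto\langle x,\pi(b)x\rangle$ on $M_J(C^*G)$. Types carry the topology of pointwise convergence, with basic neighborhoods
\[
N_m(\ph)=\{\psi:\ \|\psi(\gamma)-\ph(\gamma)\|<1/m\ \text{ whenever }|\gamma|\leq m\}.
\]
Every type $\ph$ comes from a generating tuple in its GNS representation $\pi_\ph$. A \emph{state} is the type of one unit vector. We let $\tau(\gamma)=\mathbf 1_{\gamma=1}$ and $\tau_J=\tau\otimes I_J$, so that $\tau_J$ is a trace of total mass $|J|$. A representation is \emph{tempered} if it vanishes on the ideal $\ker\lambda\subset C^*G$. Equivalently, its types are limits of types of tuples in multiples of $\lambda$.

A type has a Lebesgue decomposition $\ph=\tau_J(T\,\cdot)+\ph_s$. Here $T\geq0$ belongs to $L^1(M_J(LG))$, and $\pi_{\ph_s}$ is disjoint from $\lambda$. We put
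\[
D_G(\ph)=\tau_J(\log T)\in[-\infty,\infty),
\]
and $\Kr(\tau\,|\,\ph)=-D_G(\ph)$ when $\ph$ is a state. For $G=\mathbb Z$, the operator $T$ is the density of the matrix spectral measure and $D_G=\int\log\det T(\theta)\,d\theta/2\pi$. We often write $D_G(x)$ for $D_G(\ph_x^\pi)$, and likewise for other functions of a type.

\subsection{Randomization: flat connections on a surface}\label{sec:rand}

Let $g=g_1+g_2$ with $g_1,g_2\geq1$. For $i=1,2$, let $\Gamma_i$ be the free group on $a_{i,1},b_{i,1},\dots,a_{i,g_i},b_{i,g_i}$, and let $r_i=\prod_l[a_{i,l},b_{i,l}]$. The fundamental group of the closed orientable surface of genus $g$ is
\[
\Gamma=\Gamma_1*_{\Gamma_0}\Gamma_2,\qquad\Gamma_0=\langle c\rangle\cong\mathbb Z,\qquad c=r_1=r_2 .
\]
We abbreviate $D_{\Gamma_i}$ to $D_i$ for $i=0,1,2$, and $D_\Gamma$ to $D$.

Give $\operatorname{Hom}(\Gamma_i,\SU)=\SU^{2g_i}$ its Haar probability measure $d\rho$, and set $R_i(\rho)=\rho(r_i)$. The map $R_i$ is a submersion off a null set. For every $U\in\SU$, the quotient of the volume forms $d\rho$ and $dU$ is a measure $\nu^i_U$ on the regular points of $R_i^{-1}(U)$, and $d\rho=\nu_U^i(d\rho)\,dU$. These measures are equivariant under unitary conjugation. Let $p_i(U)$ be the mass of $\nu^i_U$. Our random representation $\pi_n=(\rho_1,\rho_2)$ of $\Gamma$ has law
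\begin{equation}\label{ABG}
\Pn=\frac1{Z_n}\int\nu_U^1\otimes\nu_U^2\,dU,\qquad Z_n=\int p_1p_2\,dU .
\end{equation}
This is the conjugation invariant lift of the normalized Atiyah--Bott--Goldman volume (\citealp{Witten}; \citealp{Sen}). In particular it does not depend on the splitting of $\Gamma$.

We need just one estimate from representation theory. By Frobenius' formula, $p_i=\sum_\chi d_\chi^{1-2g_i}\chi$, where $\chi$ runs over the irreducible characters and $d_\chi=\chi(1)$. \citet{GLM} proved that a simple compact Lie group has at most $k$ irreducible characters of degree at most $k$. The Hausdorff--Young inequality therefore gives
\[
\|p_i\|_{L^{5/2}}^{5/3}\leq\sum_\chi d_\chi^{-4/3}\leq\zeta(4/3),\qquad\text{and also}\qquad 1\leq Z_n=\sum_\chi d_\chi^{2-2g}\leq\zeta(2).
\]
For a Borel set $B$, the function $f(U)=\nu_U^i(B)$ is at most $p_i$, and $\|f\|_{L^{5/3}}\leq\|f\|_{L^1}^{1/3}\|f\|_{L^{5/2}}^{2/3}$. By H\"older's inequality,
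\begin{equation}\label{dom}
\Pn(\rho_i\in B)\leq C\operatorname{Haar}(B)^{1/3}.
\end{equation}

\subsection{Large deviations}

For nonnegative numbers $A(m)=A_n(m)$ which are nonincreasing in $m$, we define the upper and lower \emph{exponents}
\[
\uex A=\lim_{m\to\infty}\limsup_{n\to\infty}\frac1n\log A_n(m),\qquad
\lex A=\lim_{m\to\infty}\liminf_{n\to\infty}\frac1n\log A_n(m).
\]
Along any sequence $m_n\to\infty$, the upper and lower limits of $n^{-1}\log A_n(m_n)$ are at most $\uex A$ and $\lex A$ respectively. Equality holds if $m_n$ grows slowly enough. A sequence $\eps_n\geq0$ is \emph{negligible} if $n^{-1}\log\eps_n\to-\infty$.

The space of states is compact. Hence random states $\ph^{(n)}$ satisfy the large deviation principle (LDP) with speed $n$ and good rate function $I$ if and only if, for every $\ph$, both exponents of $\mathbb P(\ph^{(n)}\in N_m(\ph))$ equal $-I(\ph)$; see \citet[Section 4.1]{DZ}.

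It is convenient to work with volumes. On $J$-tuples in $\C^n$, we write $dx$ or $\vol$ for Lebesgue measure multiplied by $(n/\pi e)^{n|J|}$. A \emph{Gaussian tuple} $\xi$ has independent complex Gaussian entries of variance $1/n$, so its density is $e^{n(|J|-\|\xi\|^2)}$. In particular $\vol\{\|x\|^2\leq R\}\leq e^{n(R-|J|)}$. For a unitary matrix $V$ and a bounded vector $y$,
\begin{equation}\label{gauss}
\E|\langle y,V\xi_j\rangle|^2=O(1/n),\qquad\E\big|\langle\xi_i,V\xi_j\rangle-\delta_{ij}\tfrac1n\tr V\big|^2=O(1/n).
\end{equation}
The trace $\tr$ is not normalized. We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace norm and the Hilbert--Schmidt norm.

\section{Sum rules on groups}\label{sec:sum}

Let $\Sr$ be the set of states $\ph$ of $\Gamma$ such that $\pi_\ph(\ker\lambda)$ consists of compact operators. For $\ph\in\Sr$ and self-adjoint $a\in\C\Gamma$, the spectrum of $\pi_\ph(a)$ outside that of $\lambda(a)$ consists of isolated eigenvalues of finite multiplicity. By the structure theory of algebras of compact operators \citep[Sections 1.3 and 1.4]{Arv}, such a state has a decomposition
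\begin{equation}\label{decomp}
\pi_\ph=\pi_{\rm temp}\oplus\bigoplus_{j=1}^N\sigma_j,\qquad0\leq N\leq\infty,
\end{equation}
where $\pi_{\rm temp}$ is tempered and each $\sigma_j$ is irreducible and not tempered. We call the $\sigma_j$ the \emph{outliers} of $\ph$.

\subsection{The free case revisited}\label{sec:free}

We recall the coefficients of \citet{A2}. Let $\FF$ be free on a finite set $S$, and let $x$ be a $J$-tuple in a representation $\rho$ of $\FF$. For $f=(w,j)\in\FF\times J$, put $x_f=\rho(w)x_j$. A finite set $F\subset\FF\times J$ is \emph{grounded} if it contains $\{1\}\times J$ and is stable under deletion of the leftmost letter of a reduced word. For $s\in S^{\pm1}$ let $F_s=\{f\in F:sf\in F\}$. Let $\Delta(F)$ be the logarithm of the Gram determinant of $(x_f)_{f\in F}$, and set
\begin{equation}\label{hfree}
h_\FF(x)=\inf_{F\text{ grounded}}\Big(\Delta(F)-\sum_{s\in S}\Delta(F_s)\Big).
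\end{equation}
The bracket is $-\infty$ when $\Delta(F)=-\infty$.

Suppose that we enlarge $F$ by one element $sf$, where $f\in F$ and $s\in S^{\pm1}$. Let $u$ be the normalized component of $x_{sf}$ orthogonal to the vectors indexed by $sF_s$. The \emph{Verblunsky coefficient} $\alpha\in\C^{|F|-|F_s|}$ of this step is the projection of $u$ on the span of $(x_{f'})_{f'\in F}$, written in Gram--Schmidt coordinates. The step adds $\log(1-|\alpha|^2)$ to the bracket. Hence, along any exhaustion of $\FF\times J$,
\begin{equation}\label{hseries}
h_\FF(x)=\log\det\ph_x^\rho(1)+\sum_k\log(1-|\alpha_k|^2).
\end{equation}
If the $x_j$ are unit vectors, it follows that $h_\FF(x)\leq0$. Equality forces, by induction on $F$, that all the $x_f$ are orthonormal, that is, $\ph^\rho_x=\tau_J$. For $\FF=\mathbb Z$ and one unit vector, $-h_\FF$ is the left side of \eqref{SV}. We write $h_i$ for $h_{\Gamma_i}$, $i=1,2$.

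\subsection{New sum rule: the surface case}

For $i=1,2$, choose a set $\mathcal A_i$ of representatives of the cosets $\Gamma_0w\neq\Gamma_0$ in $\Gamma_i$. Let $\Er$ be the set of words whose letters lie alternately in $\mathcal A_1$ and $\mathcal A_2$, including the empty word $1$. Let $\Er_i$ consist of those which do not begin with a letter of $\mathcal A_i$. By the normal form theorem, $\Er$ represents the cosets $\Gamma_0\backslash\Gamma$, and $\Er_i$ represents $\Gamma_i\backslash\Gamma$. Moreover $\Er_1\cup\Er_2=\Er$ and $\Er_1\cap\Er_2=\{1\}$.

A \emph{subtree} is a finite nonempty set $E\subset\Er$ which is stable under deletion of the leftmost letter. We put $E_i=E\cap\Er_i$. If $x$ is a tuple of type $\ph$ in a representation $\pi$ of $\Gamma$, we write $Ex=(\pi(e)x)_{e\in E}$ and define
\begin{equation}\label{hE}
h_E(\ph)=h_1(E_1x)+h_2(E_2x)-D_0(Ex),\qquad h(\ph)=\inf_Eh_E(\ph).
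\end{equation}
By convention $h_E(\ph)=-\infty$ if $D_0(Ex)=-\infty$. The term $D_0(Ex)$ is itself a series \eqref{hseries}, by the matrix Szeg\H{o} theorem. So $h_E$ is a limit of combinations of finite log-determinants whose entries are values of $\ph$.

For a state $\ph$, the sum side is $\Ir(\ph)=-h(\ph)$. For an irreducible non-tempered representation $\sigma$, and the type $\psi$ of a unit vector of $\sigma$, we set
\begin{equation}\label{Fdef}
\Fr(\sigma)=\Ir\big(\tfrac12(\tau+\psi)\big)-\log2 .
\end{equation}

\begin{thm}\label{sumrule}
Let $\Gamma$ be the fundamental group of a closed orientable surface of genus $g\geq2$, and let $\ph$ be a state of $\Gamma$.
\begin{enumerate}
\item[(i)] The number $h_E(\ph)$ is nonpositive and nonincreasing in $E$. Thus, along any sequence of subtrees $E^0\subset E^1\subset\cdots$ exhausting $\Er$,
\[
\Ir(\ph)=-h_{E^0}(\ph)+\sum_{k\geq1}\big(h_{E^{k-1}}(\ph)-h_{E^k}(\ph)\big)
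\]
is a series of nonnegative terms, stopped at the first infinite one.
\item[(ii)] The number $\Fr(\sigma)$ does not depend on the unit vector, and $0<\Fr(\sigma)\leq\infty$.
\item[(iii)] If $\ph\notin\Sr$, then $\Ir(\ph)=\infty$. If $\ph\in\Sr$ has outliers $\sigma_j$, then, in $[0,\infty]$,
\begin{equation}\label{rule}
\Ir(\ph)=\Kr(\tau\,|\,\ph)+\sum_{j=1}^N\Fr(\sigma_j).
\end{equation}
\end{enumerate}
Neither $\Ir$ nor $\Fr$ depends on the splitting of $\Gamma$ or on the other choices made above.
\end{thm}

Outliers of finite cost do exist, see Remark~\ref{finite}.

\subsection{Gems}

The following statements are immediate from Theorem~\ref{sumrule}.

\begin{cor}
The series $\Ir(\ph)$ converges if and only if
\begin{enumerate}
\item $\ph\in\Sr$,
\item the outliers satisfy $\sum_j\Fr(\sigma_j)<\infty$,
\item the density $T$ of $\ph$ satisfies the Szeg\H{o} condition $\tau(\log T)>-\infty$.
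\end{enumerate}
\end{cor}

\begin{cor}
Every tempered state satisfies the Szeg\H{o}--Verblunsky identity
\[
\lim_{E\uparrow\Er}h_E(\ph)=\tau(\log T),
\]
whatever its singular part. Conversely, a state for which this identity holds with finite sides is tempered.
\end{cor}

Unlike in \eqref{KSrule}, the cost $\Fr$ is given by a series of determinants, namely \eqref{Fdef}. We do not have a closed form for it.

\section{Large deviations: main theorems}\label{sec:main}

\subsection{The main results}

Let $\ph^{(n)}$ be the type of a fixed unit vector of $\C^n$ in the random representation $\pi_n$ with law \eqref{ABG}. This state encodes the spectral measures of all the self-adjoint matrices $\pi_n(a)$, $a\in\C\Gamma$, at once.

\begin{thm}\label{LDP1}
For every type $\ph$ of $\Gamma$, both exponents of $\E\vol\{x:\ph_x^{\pi_n}\in N_m(\ph)\}$ equal $h(\ph)$. In particular, $\ph^{(n)}$ satisfies the LDP with speed $n$ and good rate function $\Ir$.
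\end{thm}

\begin{thm}\label{LDP2}
Let $\sigma$ be irreducible and not tempered, and let $\psi$ be the type of a unit vector of $\sigma$. Both exponents of $\Pn(\exists y:\ph^{\pi_n}_y\in N_m(\psi))$ equal a number $-\Fr_*(\sigma)\in[-\infty,0)$ which depends only on $\sigma$. The sequence $\ph^{(n)}$ satisfies the LDP with speed $n$ and rate function
\[
\Kr(\tau\,|\,\ph)+\sum_{j=1}^N\Fr_*(\sigma_j)\quad\text{if }\ph\in\Sr,\qquad\infty\quad\text{otherwise}.
\]
\end{thm}

\subsection{From large deviations to the sum rule}

A sequence has only one rate function, so Theorems~\ref{LDP1} and~\ref{LDP2} give Theorem~\ref{sumrule}(iii) with $\Fr_*$ in place of $\Fr$. Apply this to $\ph=(\tau+\psi)/2$. Since $\sigma$ is disjoint from $\lambda$, we have $T=1/2$ and $\pi_\ph=\lambda\oplus\sigma$. Hence $\Fr(\sigma)=\Fr_*(\sigma)$ if $\ph\in\Sr$. If $\ph\notin\Sr$, both numbers are infinite; for $\Fr_*$ this is shown in Section~\ref{sec:spec}. This proves (ii) and (iii). Part (i) is proved in Section~\ref{sec:coef}. The last assertion holds because $\Pn$ is intrinsic.

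\section{Proofs}\label{sec:proofs}

\subsection{Determinants and volumes}

\begin{lem}\label{var}
For any type $\ph$ of a group $G$,
\begin{equation}\label{varf}
D_G(\ph)=\inf\big\{\ph(b)-|J|-\tau_J(\log b):\ b\in M_J(C^*G)\text{ positive and invertible}\big\}.
\end{equation}
For $G=\Gamma$ and any subtree $E$, we have $D_0(Ex)\geq|E|\,D(x)$.
\end{lem}

\begin{proof}
Put $T_\eps=\min(T,1/\eps)+\eps$. The inequality $t-1\geq\log t$ and the multiplicativity of the Fuglede--Kadison determinant give $\tau_J(T_\eps b)-|J|\geq\tau_J(\log T_\eps)+\tau_J(\log b)$. Letting $\eps\to0$, we see that the infimum is at least $D_G(\ph)$.

Conversely, let $\beta$ be $T^{-1}$ truncated to the interval $[\eps,1/\eps]$. Since $\lambda$ and $\pi_{\ph_s}$ are disjoint, Kaplansky's density theorem shows that $\beta\oplus\eps$ is a strong limit, in $\lambda\oplus\pi_{\ph_s}$, of elements $b$ with $\eps\leq b\leq1/\eps$. So the infimum is at most $\tau_J(T\beta)+\eps\ph_s(I_J)-|J|-\tau_J(\log\beta)$. Letting $\eps\to0$ gives \eqref{varf}.

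For the last claim, define $\Lambda:M_{E\times J}(C^*\Gamma_0)\to M_J(C^*\Gamma)$ by $\Lambda(b)=|E|^{-1}\sum_{e,f\in E}e^{-1}b_{ef}f$. This is a compression by an isometry, so $\log\Lambda(b)\geq\Lambda(\log b)$ by the operator Jensen inequality. The cosets $\Gamma_0e$ are distinct, so $\tau_J\circ\Lambda=|E|^{-1}\tau_{E\times J}$. Also $\ph_x\circ\Lambda=|E|^{-1}\ph_{Ex}$. It remains to use $\Lambda(b)$ as a test element in \eqref{varf}.
\end{proof}

By \eqref{varf}, $D_G$ is upper semicontinuous and nondecreasing in $\ph$. It also satisfies
\begin{equation}\label{Dprop}
D_G(x,y)\leq D_G(x)+D_G(y),\qquad D_G(\pi(a)x)=D_G(x)+\tau_J(\log a^*a)
\end{equation}
for invertible $a\in M_J(C^*G)$. The function $h_\FF$ is upper semicontinuous too. From their definitions, $D_G$, $h_\FF$ and $h_E$ are additive on block diagonal types $\ph\oplus\psi$.

The next lemma is a form of Theorem C of \citet{A1}.

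\begin{lem}\label{quenched}
Let $\rho_n$ be representations of $G$ on $\C^n$, with $n$ in an infinite set, such that $n^{-1}\tr\rho_n\to\tau$. Put $v_n(m)=\vol\{x:\ph_x^{\rho_n}\in N_m(\ph)\}$.
\begin{enumerate}
\item[(i)] If $m_n\to\infty$, then $\limsup n^{-1}\log v_n(m_n)\leq D_G(\ph)$.
\item[(ii)] If there are tuples $y_n$ with $\ph_{y_n}^{\rho_n}\to\ph$, then $\liminf n^{-1}\log v_n(m)\geq D_G(\ph)$ for each $m$.
\end{enumerate}
\end{lem}

\begin{proof}
For $b$ as in \eqref{varf},
\[
v_n(m_n)\leq e^{n\ph(b)+o(n)}\int e^{-n\langle x,\rho_n(b)x\rangle}dx=e^{n(\ph(b)-|J|-\tau_J(\log b))+o(n)}.
\]
This proves (i). For (ii), we may assume $D_G(\ph)>-\infty$. By truncation and Kaplansky's theorem, choose a positive invertible $a\in M_J(C^*G)$ which is close to $T^{1/2}$ in $L^2(\tau_J)$ and has $\tau_J(\log a^2)\geq D_G(\ph)-\eps$. The GNS tuple of $\ph$ is generating, so there is $a'\in M_J(\C G)$ such that $\rho_n(a')y_n$ has type close to $\ph_s$ for large $n$.

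By \eqref{gauss}, with probability at least $1/2$ a Gaussian tuple $\xi$ satisfies $\|\xi\|^2\geq|J|-\eps$ and $\rho_n(a)\xi+\rho_n(a')y_n$ has type in $N_m(\ph)$. These $\xi$ fill a volume at least $e^{-n\eps}/2$. The affine map multiplies volumes by $\det\rho_n(a)^2=e^{n\tau_J(\log a^2)+o(n)}$.
\end{proof}

Since the lemma holds for every sequence, its bounds are uniform over representations whose normalized trace is close enough to $\tau$ and, for (ii), which contain a tuple of type close enough to $\ph$.

\subsection{Haar representations of one piece}

Part (i) of the following lemma is due to \citet[Theorems A and B]{A2}.

\begin{lem}\label{haar}
Let $\rho$ be Haar distributed in $\operatorname{Hom}(\FF,\SU)$.
\begin{enumerate}
\item[(i)] Both exponents of $\E\vol\{x:\ph_x^\rho\in N_m(\psi)\}$ equal $h_\FF(\psi)$.
\item[(ii)] Outside an event of negligible probability,
\begin{equation}\label{smalltr}
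|\tr\rho(w)|\leq n^{3/4}\qquad\text{for all }w\neq1\text{ with }|w|\leq\log^3n .
\end{equation}
\item[(iii)] Let $m\leq\log\log\log n$. Suppose that $(\rho',z')$ has a density with respect to $d\rho\,dz$ which depends only on the vectors $\rho'(w)z'_j$, $|w|\leq m$, $j\in J$. For large $n$, it can be coupled with $\rho$ so that $\rank(\rho(s)-\rho'(s))\leq(\log n)^{1/5}$ for all $s\in S$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a linearly independent tuple $x$, and reveal the vectors $x_f$ one at a time along grounded sets. Given $(x_f)_{f\in F}$, the matrices $\rho(s)$, $s\in S$, are independent, and each is uniform on the coset
\begin{equation}\label{coset}
\{V\in\SU:\ Vx_f=x_{sf}\text{ for }f\in F_s\}.
\end{equation}
So the vector $u$ of Section~\ref{sec:free} is uniform on the unit sphere of a space of dimension $n-|F_s|$. The coefficient $\alpha$ is then independent of the past, with density proportional to $(1-|\alpha|^2)^{n-|F|-1}$ on the unit ball. The normalizing constant is polynomial in $n$.

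(i) Under $dx$, the initial Gram matrix has exponent $\log\det$, by Wishart's formula. The Gram matrix of $(x_f)_{f\in F}$ corresponds to the initial Gram matrix and the coefficients, homeomorphically where it is nonsingular. So the exponent of a nonsingular Gram matrix is the bracket in \eqref{hfree}. Near a singular one, either the initial determinant is close to $0$ or some $|\alpha|$ is close to $1$, and the exponent is $-\infty$. Taking the infimum over $F$ gives (i).

(ii) Let $x_0$ be a unit vector, and let $x_1,\dots,x_{|w|}$ be its images under the successive suffixes of $w$. At each step,
\[
\operatorname{dist}^2\big(x_{l+1},\operatorname{span}(x_0,\dots,x_l)\big)\geq(1-|\alpha|^2)\operatorname{dist}^2\big(x_l,\operatorname{span}(x_0,\dots,x_{l-1})\big),
\]
and $\E|\alpha|^2\leq2|w|/n$. Hence $\E|\langle x_0,\rho(w)x_0\rangle|^2\leq2|w|^2/n$, and so $|\E\tr\rho(w)|\leq|w|\sqrt{2n}$.

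On a product of copies of $\SU$ with the Hilbert--Schmidt metric, a real $K$-Lipschitz function exceeds its mean by $t$ with probability at most $\exp(-(n-2)t^2/24K^2)$ \citep[Theorem 5.17]{Meckes}. Here $K=|w|\sqrt n$. Thus \eqref{smalltr} fails for a given word with probability at most $4\exp(-n^{3/2}/C\log^6n)$, and there are at most $\exp(C\log^3n)$ words.

(iii) Let $F=\{|w|\leq m\}\times J$. Sample the vectors indexed by $F$ according to their law under $(\rho',z')$, and sample $\rho$ independently. For each $s$, choose $W_s\in\SU$ such that $W_s\rho(s)$ lies in \eqref{coset} and $\rank(W_s-I)\leq2|F|+1$. We can take $W_s$ to be a measurable function of the sampled vectors and of $(\rho(s)x_f)_{f\in F_s}$. The law of $W_s\rho(s)$ is then invariant under right multiplication by the stabilizer of $(x_f)_{f\in F_s}$, so it is uniform on the coset. This is the required conditional law of $\rho'(s)$. Finally $|F|\leq(\log\log n)^C$.
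\end{proof}

We record two consequences. By (i), (ii) and Lemma~\ref{quenched}(i),
\begin{equation}\label{hleD}
h_\FF\leq D_\FF .
\end{equation}
Next, let $\psi'$ be obtained from $\psi$ by adding nonnegative multiples of $\tau$ to its diagonal entries. Translation by multiples of independent Gaussian vectors preserves volume. By \eqref{gauss} and (ii), it takes types near $\psi$ to types near $\psi'$ with high probability. Hence
\begin{equation}\label{noiseup}
h_\FF(\psi')\geq h_\FF(\psi).
\end{equation}

The gluing rests on the next two lemmas, which are proved in the appendices. The first compares the fibers of $R_i$ over nearby holonomies.

\begin{lem}\label{transport}
Let $i\in\{1,2\}$ and $\eta_n\to0$. There are numbers $\eta_n'\to0$ and conjugation invariant sets $\Gr_n^i\subset\operatorname{Hom}(\Gamma_i,\SU)$, with complements of negligible Haar measure, on which \eqref{smalltr} holds and which have the following property for large $n$. For every $X\in\su$ with $\|X\|_2\leq\eta_n$ and $\|X\|_1\leq\log n$, there is a map $\Theta$ on $\Gr_n^i$ which moves each generator by at most $\eta'_n$ in $\|\cdot\|_2$ and satisfies
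\[
\Theta_*\big(\nu_U^i|_{\Gr^i_n}\big)\leq e^{n\eta'_n}\,\nu^i_{e^XU}\qquad\text{for all }U\in\SU .
\]
\end{lem}

The second produces such perturbations. We call $U\in\SU$ \emph{equidistributed} if $|\tr U^k|\leq n^{4/5}$ for $1\leq k\leq\log n$. We regard $U$ as the representation of $\Gamma_0$ sending $c$ to $U$.

\begin{lem}\label{wvn}
Let $\psi_0$ be a type of $\Gamma_0$ and let $m_n\to\infty$. There is a sequence $\eta_n\to0$ with the following property for large $n$. Suppose that $U,U'\in\SU$ are equidistributed, that $\rank(U-U')\leq(\log n)^{1/4}$, and that $\ph_z^U$ and $\ph_{z'}^{U'}$ lie in $N_{m_n}(\psi_0)$. Then there are a unitary matrix $V$ and $X\in\su$ such that
\[
VU'V^*=e^XU,\qquad\|X\|_1\leq\log n,\qquad\|X\|_2+\|Vz'-z\|\leq\eta_n .
\]
The tuples $z,z'$ are allowed to be empty.
\end{lem}

\subsection{Gluing the two pieces}

Fix a finite set $J$, a subtree $E$ and $\kappa>0$. The orbit $Ex$ of a tuple in $\C^n$ has no density, so we add some noise. Let $(\xi_e)$ be independent Gaussian $J$-tuples. The \emph{noisy orbit} $z=(z_e)_{e\in E}$ of $x$ is defined by
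\begin{equation}\label{orbit}
z_1=x,\qquad z_e=\pi_n(w)z_{e'}+\sqrt\kappa\,\xi_e\quad\text{if }e=we'\text{ has first letter }w .
\end{equation}
Let $\phi_\kappa$ be the density of $\sqrt\kappa\,\xi_e$. If $x$ is distributed according to $dx$, then $z$ has density $k_1(\rho_1,z)k_2(\rho_2,z)$, where
\[
k_i(\rho,z)=\prod_{e=we'\in E\setminus E_i}\phi_\kappa\big(z_e-\rho(w)z_{e'}\big).
\]
Each factor involves only one piece of the surface.

Let $\zeta$ be an $(E\times J)$-tuple in some representation of $\Gamma$, and let $\psi_0,\psi_1,\psi_2$ be its types on $\Gamma_0,\Gamma_1,\Gamma_2$. For $i=1,2$ we put $W_i^m(\rho,z)=k_i(\rho,z)\mathbf 1\{\ph^\rho_z\in N_m(\psi_i)\}$ and
\[
M_i(m)=\iint W_i^m\,d\rho\,dz,\qquad\Psi(m)=Z_n\,\E\int W_1^m(\rho_1,z)W_2^m(\rho_2,z)\,dz .
\]
Thus $M_i$ refers to the Haar model, and $\Psi$ to the surface model.

\begin{prop}\label{glue}
If $d=D_0(\zeta)>-\infty$, then
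\[
\lex M_1+\lex M_2-d\ \leq\ \lex\Psi\ \leq\ \uex\Psi\ \leq\ \uex M_1+\uex M_2-d .
\]
\end{prop}

\begin{proof}
Write $a\lesssim b$ if $a\leq e^{o(n)}b$ up to a negligible additive term. It suffices to show that for each sequence $m=m_n$ which tends to infinity slowly enough, there is a sequence $m'\to\infty$ such that
\begin{equation}\label{goal}
\Psi(m)\lesssim e^{-nd}M_1(m')M_2(m'),\qquad e^{-nd}M_1(m)M_2(m)\lesssim\Psi(m').
\end{equation}
We may assume that $m\leq\log\log\log n$ and that $M_i(m)>0$. Set
\[
\ell_i^m(U,z)=\int W_i^m(\rho,z)\,\nu^i_U(d\rho),\qquad f_i^m(U)=\int\ell^m_i(U,z)\,dz ,
\]
so that $\Psi(m)=\iint\ell_1^m\ell_2^m\,dU\,dz$. The function $\ell_i^m(U,\cdot)$ vanishes outside
\[
\Omega(U)=\{z:\ \ph_z^U\in N_{\lfloor m/4g\rfloor}(\psi_0)\}.
\]
Equidistributed matrices have an unbounded number of eigenvalues in each arc, so they approximately realize every matrix measure on $\T$. By Lemma~\ref{quenched}, if $m$ grows slowly enough,
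\begin{equation}\label{Omega}
\vol\Omega(U)=e^{nd+o(n)}\quad\text{uniformly over equidistributed }U.
\end{equation}

\medskip\noindent\textbf{Comparison of densities.}
Take $\eta_n$ from Lemma~\ref{wvn}, valid both for tuples in $\Omega$ and for empty tuples. Take $\Gr_n^i$ from Lemma~\ref{transport}. A hat on $\ell_i$, $f_i$ or $p_i$ means that $\nu^i_U$ is restricted to $\Gr_n^i$. The functions $W_i^m$ are bounded by $e^{Cn}$ and supported on bounded $z$. So by \eqref{dom}, adding or removing a hat changes each integral below by a negligible amount.

We claim that there is $m'\to\infty$, with $m'\leq m$, such that
\begin{equation}\label{compare}
\hat\ell_i^m(U,z)\leq e^{o(n)}\ell_i^{m'}(U',z'),\qquad\hat p_i(U)\leq e^{o(n)}p_i(U'),
\end{equation}
uniformly over $\rank(U-U')\leq(\log n)^{1/4}$, $z\in\Omega(U)$ and $z'\in\Omega(U')$. Indeed, if a left side is not zero, then \eqref{smalltr} and the rank bound show that $U$ and $U'$ are both equidistributed. Lemma~\ref{wvn} gives $V$ and $X$, and Lemma~\ref{transport} gives $\Theta$. The pair $(\Theta\rho,Vz')$ is within $o(1)$ of $(\rho,z)$. On bounded sets of $z$, the function $n^{-1}\log k_i$ and each value of the type are Lipschitz, uniformly in $n$. Hence $W_i^m(\rho,z)\leq e^{o(n)}W_i^{m'}(\Theta\rho,Vz')$ for a slow enough $m'$. Integrating over $\rho$ gives
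\[
\hat\ell_i^m(U,z)\leq e^{o(n)}\ell_i^{m'}(e^XU,Vz')=e^{o(n)}\ell_i^{m'}(U',z').
\]
The same argument without $z$ gives the second inequality.

By the \emph{coupling for $W_i^m$} we mean the following. The pair $(\rho',z')$ has density $W_i^m/M_i(m)$ and is coupled with a Haar $\rho$ by Lemma~\ref{haar}(iii). We put $U=R_i(\rho)$ and $U'=R_i(\rho')$. Then $U$ has density $p_i$, the pair $(U',z')$ has density $\ell_i^m/M_i(m)$, and $\rank(U-U')\leq(\log n)^{1/4}$. So \eqref{compare} applies, with $U$ and $U'$ in either order.

\medskip\noindent\textbf{Upper bound.}
Use the coupling for $W_2^m$. If $\hat\ell_1^m(U',z')\neq0$, then $U$ is equidistributed. We may therefore average \eqref{compare} over $z\in\Omega(U)$ and use \eqref{Omega}. This gives
\[
\Psi(m)\lesssim M_2(m)\,\E\,\hat\ell_1^m(U',z')\lesssim M_2(m)e^{-nd}\,\E f_1^{m'}(U)=M_2(m)e^{-nd}\int p_2f_1^{m'}\,dU .
\]
With the coupling for $W_1^{m'}$,
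\[
\int p_2f_1^{m'}\,dU\lesssim M_1(m')\,\E\,\hat p_2(U')\lesssim M_1(m')\,\E\,p_2(U)=M_1(m')Z_n .
\]
Since $M_2(m)\leq M_2(m')\leq e^{Cn}$, the first half of \eqref{goal} follows.

\medskip\noindent\textbf{Lower bound.}
With the coupling for $W_1^m$, we have $\E\,\hat p_2(U)=Z_n-o(1)\geq1/2$. So \eqref{compare} gives
\begin{equation}\label{oneside}
M_1(m)\leq e^{o(n)}M_1(m)\,\E\,p_2(U')=e^{o(n)}\int p_2f_1^m\,dU .
\end{equation}
Now use the coupling for $W_2^m$. Integrating \eqref{compare} over $z\in\Omega(U)$, we get
\[
\int p_2f_1^m\,dU\lesssim\E\hat f_1^m(U)\lesssim e^{nd}\,\E\,\ell_1^{m'}(U',z')\leq e^{nd}\,\frac{\Psi(m')}{M_2(m)} .
\]
These two estimates give the second half of \eqref{goal}.
\end{proof}

\subsection{LDP with the coefficient side}\label{sec:coef}

Define $N_m^E(\ph)$ like $N_m(\ph)$, but with constraints only at elements of $E^{-1}(\Gamma_1\cup\Gamma_2)E$.

\begin{prop}\label{entropy}
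Let $x$ have type $\ph$, and suppose that $D_0(Ex)>-\infty$. Then both exponents of
\[
A(m)=\E\vol\{y:\ \ph_y^{\pi_n}\in N_m^E(\ph)\}
\]
equal $h_E(\ph)$. Moreover, for each $m$,
\begin{equation}\label{traces}
\Pn\big(n^{-1}\tr\pi_n\notin N_m(\tau)\big)\quad\text{is negligible.}
\end{equation}
\end{prop}

\begin{proof}
For a state $\theta$ of $\Gamma$, we build a model $\zeta=\zeta^{\kappa,\theta}$ of the noisy orbit. It is given by the recursion \eqref{orbit} in the direct sum of $\pi_\ph$ and copies of $\pi_\theta$, where the vectors $\xi_{e,j}$ are the cyclic vectors of distinct copies. Then $\zeta=Ex\oplus\sqrt\kappa\,\zeta'$, with $\zeta'$ independent of $\kappa$. By monotonicity and upper semicontinuity of $D_0$,
\begin{equation}\label{D0lim}
D_0(\zeta)\geq D_0(Ex),\qquad\lim_{\kappa\to0}D_0(\zeta)=D_0(Ex).
\end{equation}

\medskip\noindent\textbf{Upper bound.}
The space of states is compact. So there is a state $\theta$ such that adding the constraint $n^{-1}\tr\pi_n\in N_m(\theta)$ does not decrease $\uex A$. Suppose that the trace is close to $\theta$, and that the type of $y$ is close to $\ph$ on $E^{-1}(\Gamma_1\cup\Gamma_2)E$. By \eqref{gauss}, with probability at least $1/2$ the noisy orbit of $y$ has types close to those of $\zeta$ on $\Gamma_1$ and $\Gamma_2$. Hence $\uex A\leq\uex\Psi$.

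The kernel $k_i$ has integral $1$ in the variables $(z_e)_{e\notin E_i}$. So Lemma~\ref{haar}(i) gives $\uex M_i\leq h_i(\zeta_{E_i})$. By Proposition~\ref{glue},
\[
\uex A\leq h_1(\zeta_{E_1})+h_2(\zeta_{E_2})-D_0(\zeta).
\]
We let $\kappa\to0$, and use \eqref{D0lim} and the upper semicontinuity of $h_i$. This yields $\uex A\leq h_E(\ph)$.

\medskip\noindent\textbf{Traces.}
Let $\theta$ be a state such that $\Pn(n^{-1}\tr\pi_n\in N_m(\theta))$ has a finite upper exponent $-M$. By compactness, \eqref{traces} will follow if we show that $\theta=\tau$. The state $\theta$ is conjugation invariant. It agrees with $\tau$ on $\Gamma_1\cup\Gamma_2$, by Lemma~\ref{haar}(ii) and \eqref{dom}.

Suppose that $\theta\neq\tau$. Choose $c^je\neq1$, with $e\in\Er$ and $\theta(c^je)\neq0$, such that $e$ has as few letters as possible. It has at least two. Write $e=we'$ with $w\in\mathcal A_i$. In this step only, let $E$ be the set of suffixes of $e'$, and let $x$ have type $\theta$. If $f$ and $uf$ are distinct elements of $E$, then $\theta(f^{-1}c^luf)=\theta(c^lu)=0$ for all $l$, by minimality. So $D_0(Ex)=0$. On the other hand, $1$ and $e'$ are distinct elements of $E_i$, and $\theta(c^jwe')\neq0$. So the type of $E_ix$ on $\Gamma_i$ is not $\tau_{E_i}$. By the remark after \eqref{hseries}, $h_E(\theta)<0$.

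When the trace is close to $\theta$, a Gaussian $k$-tuple has type close to $\theta\otimes I_k$ with probability at least $1/2$. Such tuples fill a volume with exponent at least $0$. The upper bound then gives $-M\leq h_E(\theta\otimes I_k)=kh_E(\theta)$ for every $k$. This is a contradiction.

\medskip\noindent\textbf{Lower bound.}
Now take $\theta=\tau$. For $1\neq f\in E$, the component of $\zeta_e$ in the copies of $\lambda$ attached to $f$ is $\sqrt\kappa\,\lambda(ef^{-1})\xi_f$ if $f$ is a suffix of $e$, and is zero otherwise. The cosets $\Gamma_ie$, $e\in E_i$, are distinct, and this has two consequences.

First, the type of $\zeta_{E_i}$ on $\Gamma_i$ is that of $E_ix$ plus diagonal multiples of $\tau$. Second, let $f\in E\setminus E_i$ be a suffix of $e\in E_i$. Then $ef^{-1}\notin\Gamma_i$, because the representative of $\Gamma_if$ in $E_i$ is shorter than $f$. So the vectors $\xi_f$, $f\notin E_i$, are orthogonal to all the $\Gamma_i$-translates of $\zeta_{E_i}$.

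In the Haar model, suppose then that \eqref{smalltr} holds and that $z_{E_i}$ has type close to that of $\zeta_{E_i}$. If the other components are sampled from $k_i$, then \eqref{gauss} shows that $z$ has type close to $\psi_i$ with probability at least $1/2$. By Lemma~\ref{haar} and \eqref{noiseup},
\[
\lex M_i\geq h_i(\zeta_{E_i})\geq h_i(E_ix).
\]
Proposition~\ref{glue} now gives $\lex\Psi\geq h_1(E_1x)+h_2(E_2x)-D_0(\zeta)$.

Fix $m_0$. If $m$ is large and $W_1^mW_2^m\neq0$, then $\|z_e-\pi_n(w)z_{e'}\|^2\leq2\kappa|J|$ for all $e=we'\in E$. Hence $\|z_e-\pi_n(e)z_1\|\leq C\sqrt\kappa$. If $\kappa$ is small and $m$ is large, this forces the type of $z_1$ into $N^E_{m_0}(\ph)$. Since $k_1k_2$ has integral $1$ in the variables $(z_e)_{e\neq1}$, we get $\Psi(m)\leq Z_nA(m_0)$. Letting $\kappa\to0$ and then $m_0\to\infty$, we conclude from \eqref{D0lim} that $\lex A\geq h_E(\ph)$.
\end{proof}

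\begin{proof}[Proof of Theorem~\ref{LDP1} and of Theorem~\ref{sumrule}(i)]
The sets $E^{-1}(\Gamma_1\cup\Gamma_2)E$ increase with $E$ and exhaust $\Gamma$. By \eqref{Dprop}, if $D_0(Ex)=-\infty$, the same is true for every larger subtree. So Proposition~\ref{entropy} shows that $h_E(\ph)$ is nonincreasing in $E$, for any type $\ph$. For a state it is nonpositive, by the bound on the volume of a ball.

If all the $D_0(Ex)$ are finite, the proposition also shows that both exponents in Theorem~\ref{LDP1} equal $\inf_Eh_E(\ph)$. Otherwise $D(\ph)=-\infty$ by Lemma~\ref{var}. Then both exponents are $-\infty=h(\ph)$, by \eqref{traces} and Lemma~\ref{quenched}(i).

Finally, $\Pn$ is conjugation invariant, so the fixed unit vector may be replaced by a uniform one. The shell $\{|\|x\|^2-1|<1/m\}$ has a volume with exponent $0$. In polar coordinates we see that, for a state $\ph$, both exponents of $\Pn(\ph^{(n)}\in N_m(\ph))$ equal $h(\ph)$.
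\end{proof}

\subsection{LDP with the spectral side}\label{sec:spec}

We follow the argument for the three-entropy formula of \citet{A2}. For a type $\ph$, put
\[
B_\ph(m)=\Pn\big(\exists y:\ph_y^{\pi_n}\in N_m(\ph)\big),\qquad\Fr_*(\ph)=-\uex B_\ph\geq0 .
\]
The function $\Fr_*$ is lower semicontinuous. By Lemma~\ref{quenched} and \eqref{traces}, each exponent of the expected volume is $D(\ph)$ plus the corresponding exponent of $B_\ph$. So Theorem~\ref{LDP1} gives
\begin{equation}\label{three}
h(\ph)=D(\ph)-\Fr_*(\ph),
\end{equation}
and the two exponents of $B_\ph$ agree when $D(\ph)>-\infty$.

Every tuple in $\pi_\ph$ is a limit of images of the GNS tuple under matrices over $\C\Gamma$. Hence, if $\psi$ is a limit of types of tuples in $\pi_\ph$, each exponent of $B_\psi$ is at least that of $B_\ph$. Now $\ph$ is the type of a tuple in $\pi_{\ph+\tau_J}$. Conversely, adding a Gaussian tuple turns a type near $\ph$ into one near $\ph+\tau_J$, by \eqref{traces}. So $B_\ph$ and $B_{\ph+\tau_J}$ have the same exponents. Since $D(\ph+\tau_J)\geq0$, the two exponents of $B_\ph$ always agree, and
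\[
\Fr_*(\ph)=D(\ph+\tau_J)-h(\ph+\tau_J).
\]
The function $h$ is a monotone limit of additive functions. It follows that $\Fr_*(\ph\oplus\psi)=\Fr_*(\ph)+\Fr_*(\psi)$.

For a representation $\sigma$, let $\Fr_*(\sigma)$ be the supremum of $\Fr_*$ over the types of its tuples. By the above, $\Fr_*(\pi_\ph)=\Fr_*(\ph)$, and $\Fr_*$ is additive on finite direct sums. By lower semicontinuity, it is additive on countable direct sums. Since $\Fr_*(\tau_J)=0$, it vanishes on tempered representations. The converse is proved in the next subsection.

\begin{prop}\label{positive}
If $\psi$ is a state with $\Fr_*(\psi)=0$, then $\pi_\psi$ is tempered.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{LDP2}]
The first assertion is now clear. If $\ph\in\Sr$, then \eqref{decomp} gives $\Fr_*(\ph)=\sum_j\Fr_*(\sigma_j)$.

If $\ph\notin\Sr$, there are $a\in\ker\lambda$ and an orthonormal sequence $(y_l)$ with $\|\pi_\ph(a)y_l\|\geq1$. Along a subsequence, the types of the $y_l$ converge to a state $\psi$. It satisfies $\psi(a^*a)\geq1$, so it is not tempered. Since $y_l\to0$ weakly, $\psi\otimes I_k$ is a limit of types of tuples $(y_{l_1},\dots,y_{l_k})$. Thus $\Fr_*(\ph)\geq k\Fr_*(\psi)$ for every $k$, and $\Fr_*(\ph)=\infty$ by Proposition~\ref{positive}.

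The theorem follows from \eqref{three} and Theorem~\ref{LDP1}.
\end{proof}

\begin{rem}\label{finite}
The proof of \eqref{oneside} applies to any event which depends on finitely many vectors $\rho_1(w)x$. The event that $\operatorname{Re}\ph^{(n)}(s)\geq1-\eps$ for all generators $s$ of $\Gamma_1$ has Haar probability at least $e^{-C_\eps n}$. It therefore has $\Pn$-probability at least $e^{-C_\eps n-o(n)}$. So this closed set contains a state of finite rate. For small $\eps$ that state is not tempered, because $\Gamma_1$ is not amenable. Hence $0<\Fr(\sigma)<\infty$ for some $\sigma$.
\end{rem}

\subsection{Positivity of the cost of an outlier}

We use the following ping-pong criterion, which is proved in Appendix 2.

\begin{lem}\label{pingpong}
Let $\pi$ be a representation of $\Gamma$ whose restrictions to $\Gamma_1$ and $\Gamma_2$ are tempered. Suppose that an orthogonal projection $Q$ commutes with $\pi(c)$ and satisfies
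\[
Q\pi(w)Q=0\quad(w\in\Gamma_1\setminus\Gamma_0),\qquad(1-Q)\pi(w)(1-Q)=0\quad(w\in\Gamma_2\setminus\Gamma_0).
\]
Then $\pi$ is tempered.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{positive}]
Let $\sigma=\pi_\psi$. For $a\in\C\Gamma_i$ and Haar distributed $\rho$, the theorem of \citet{CM} states that $\|\rho(a)\|\to\|\lambda(a)\|$ in probability. It is stated for the full unitary group, but a Haar unitary matrix is a Haar element of $\SU$ times a scalar within $2\pi/n$ of $1$. By concentration and \eqref{dom}, the event $\|\pi_n(a)\|>\|\lambda(a)\|+\eps$ has exponentially small probability. Since $\Fr_*(\sigma)=0$, the restrictions of $\sigma$ to $\Gamma_1$ and $\Gamma_2$ are tempered.

Fix a small $t>0$, and let $(\pi,H,x)$ be the GNS triple of $\ph=\tau+t\psi$. Then $\sigma\subset\pi\subset\lambda\oplus\sigma$, so \eqref{three} gives $h(\ph)=D(\ph)\geq0$. By \eqref{hleD} and Lemma~\ref{var}, for every subtree $E$,
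\begin{equation}\label{start}
0\leq D_0(Ex)\leq D_1(E_1x)+D_2(E_2x).
\end{equation}
From this we construct a projection which nearly satisfies the conditions of Lemma~\ref{pingpong}.

\medskip\noindent\textbf{Innovations.}
Enumerate $\Er$ as $e_0=1,e_1,\dots$ so that the initial segments are subtrees. For $i=0,1,2$, let $P^i_j$ be the projection onto the orthogonal complement of the $\Gamma_i$-invariant subspace generated by $\pi(e_l)x$, $l<j$. For $i=1,2$, this subspace is already generated by the vectors with $e_l\in\Er_i$. Put $y_j=P_j^0\pi(e_j)x$.

By \eqref{Dprop}, $D_i$ is unchanged if we subtract from one vector of a tuple a $\C\Gamma_i$-combination of the others. Indeed, a unipotent triangular matrix has Fuglede--Kadison determinant $1$. Subadditivity and upper semicontinuity then give, for an initial segment $E$,
\[
D_i(E_ix)\leq\sum_{e_j\in E_i}D_i(P_j^iy_j)\quad(i=1,2),\qquad D_0(Ex)\leq\sum_{e_j\in E}D_0(y_j).
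\]
The last inequality is an equality. To see this, let $q_j$ be the spectral density of $y_j$ for $\pi(c)$. The density matrix of $(\pi(e_l)x)_{l\leq j}$ is the sum of $\operatorname{diag}(0,\dots,0,q_j)$ and a positive matrix with the same upper left block. So its determinant is at least $q_j$ times the preceding one.

In particular each $D_0(y_j)$ is finite. For $e_j\in\Er_i$, set $d^i_j=D_0(y_j)-D_i(P^i_jy_j)$. Only $e_0$ belongs to both $\Er_1$ and $\Er_2$, so \eqref{start} yields
\begin{equation}\label{deficit}
\sum_{i=1,2}\ \sum_{e_j\in E_i}d_j^i\leq D_0(x)\leq t .
\end{equation}

\medskip\noindent\textbf{Wandering vectors.}
Let $v_j$ be the image under $q_j^{-1/2}(\pi(c))$ of the absolutely continuous component of $y_j$. The $\Gamma_0$-cyclic subspaces of the $y_j$ are orthogonal and span $H$. So the vectors $\pi(c)^kv_j$ form an orthonormal basis of the absolutely continuous subspace of $\pi(c)$.

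By truncation and Lusin's theorem, $v_j$ is a limit of vectors $f(\pi(c))y_j$, with $f$ continuous and strictly positive and $\int\log f^2\,d\theta/2\pi\to-D_0(y_j)$. Since $P_j^i$ commutes with $\pi(c)$, \eqref{Dprop} and upper semicontinuity give $D_i(P_j^iv_j)\geq-d_j^i$. This vector has norm at most $1$, so $d_j^i\geq0$. Then \eqref{deficit} shows that $d_j^i$ is finite.

The density $T$ of $P_j^iv_j$ on $\Gamma_i$ therefore has trivial kernel. Hence the $\Gamma_i$-cyclic subspace of this vector is of the form $\ell^2(\Gamma_i)\oplus H_s$, and the first component of the vector is $T^{1/2}$. Let $v_j^i$ be the vector $\delta_1\oplus0$ of this subspace. By Jensen's inequality,
\[
\langle v_j^i,v_j\rangle=\tau(T^{1/2})\geq e^{-d_j^i/2},\qquad\text{so}\qquad\|v_j^i-v_j\|^2\leq d_j^i .
\]
For fixed $i$, these cyclic subspaces lie in the ranges of the projections $P_j^i-P^i_{j+1}$, so they are mutually orthogonal. We have shown that
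\begin{equation}\label{wander}
\{\pi(w)v_j^i:\ w\in\Gamma_i,\ e_j\in\Er_i\}\ \text{ is orthonormal for }i=1,2,\qquad\sum_{i,j}\|v_j^i-v_j\|^2\leq t .
\end{equation}
Let $\hat Q_i$ be the projection onto the span of the $\pi(c)^kv_j^i$. Then $\hat Q_i\pi(w)\hat Q_i=0$ for $w\in\Gamma_i\setminus\Gamma_0$.

\medskip\noindent\textbf{Removing a small spectral set.}
The absolutely continuous subspace of $\pi(c)$ contains all the $v_j^i$. We identify it with $L^2(\T;\ell^2)$. By \eqref{wander} and Markov's inequality, there is an open set $B\subset\T$ of normalized measure $|B|\leq2\sqrt t$ which carries the singular part of $\pi(c)$, and outside which
\[
\sum_{i,j}|v_j^i(\theta)-v_j(\theta)|^2\leq\sqrt t\quad\text{almost everywhere.}
\]
Let $P_B=\mathbf 1_B(\pi(c))$. Let $Q_i$ be the projection onto the vectors $\sum_{e_j\in\Er_i}f_j(\pi(c))v_j$ with all $f_j=0$ on $B$. Replacing $v_j$ by $v_j^i$ in such a sum and using the Cauchy--Schwarz inequality, we get $\|(1-\hat Q_i)Q_i\|\leq t^{1/4}$. Therefore
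\begin{equation}\label{QQ}
\|Q_i\pi(w)Q_i\|\leq2t^{1/4}\qquad(w\in\Gamma_i\setminus\Gamma_0).
\end{equation}

Put $Q=Q_1+P_B$. This projection commutes with $\pi(c)$, and $1-Q\leq Q_2$. Let $w\in\Gamma_1\setminus\Gamma_0$. The subgroup $\Gamma_0$ is maximal cyclic in the free group $\Gamma_1$, so $w^{-1}c^kw\notin\Gamma_0$ for $k\neq0$. Hence, for $y$ in the range of $\hat Q_1$, the spectral measure of $\pi(w)y$ is a multiple of Lebesgue measure. It follows that $\|P_B\pi(w)\hat Q_1\|\leq|B|^{1/2}$, and the same holds for $w^{-1}$.

The elements $c$ and $wcw^{-1}$ do not commute, so they freely generate a free group. The product of two free projections of trace $|B|\leq1/2$ has norm $2\sqrt{|B|(1-|B|)}$ \citep{VDN}. Since $\pi$ is tempered on $\Gamma_1$, we get $\|\pi(f(c)wf(c))\|\leq2|B|^{1/2}$ for every continuous $f$ with $0\leq f\leq\mathbf 1_B$. As $B$ is open, we may let $f$ increase to $\mathbf 1_B$, and then $\|P_B\pi(w)P_B\|\leq2|B|^{1/2}$.

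Together with \eqref{QQ}, these bounds show that $Q$ satisfies the two equations of Lemma~\ref{pingpong} up to errors $Ct^{1/4}$ in norm. Take an ultraproduct of the triples $(\pi,H,Q)$ as $t\to0$. The resulting representation contains $\sigma$, is tempered on $\Gamma_1$ and $\Gamma_2$, and satisfies the equations exactly. By Lemma~\ref{pingpong}, $\sigma$ is tempered.
\end{proof}

\section{Appendix 1: Proof of Lemma~\ref{transport}}

We may assume $\eta=\eta_n\geq1/\log n$, and we put $\eps=\eta^{1/2}$. We drop the index $i$. Only the first two generators $a,b$ will be moved, and we write $\Ad w$ for $\Ad\rho(w)$. A tangent vector is a pair $Y=(Y_a,Y_b)\in\su^2$, acting by $\dot\rho(s)=Y_s\rho(s)$. Differentiating the commutator $aba^{-1}b^{-1}$ gives
\[
\dot RR^{-1}=\mathcal DY:=\big(1-\Ad(aba^{-1})\big)Y_a+\big(\Ad a-\Ad(aba^{-1}b^{-1})\big)Y_b .
\]
Put $u=aba^{-1}$ and $v=aba^{-1}b^{-1}a^{-1}$. Then $\mathcal D\mathcal D^*=8(1-\Phi)$, where
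\[
\Phi=\tfrac12+\tfrac18\big(\Ad u+\Ad u^{-1}+\Ad v+\Ad v^{-1}\big)
\]
satisfies $0\leq\Phi\leq1$ on $\su$. Let $\operatorname{gap}(\rho)=1-\|\Phi\|$. We define $\Gr_n$ by \eqref{smalltr} and the condition $\operatorname{gap}(\rho)\geq2\eps$.

\subsection{The gap}

The pair $(u,v)$ is conjugate to $(b,ba^{-1}b^{-1})$, so it is a free basis of $\langle a,b\rangle$. Hence $\rho(u)$ and $\rho(v)$ are independent Haar matrices.

Suppose that $\operatorname{gap}(\rho)<2\eps$. We argue as in the quantum Cheeger inequality of \citet{Has}. Take a top eigenvector of $\Phi$ and diagonalize it as a matrix. Its eigenvalues are $\sqrt{-1}\,t_j$, with $t_j$ real and $\sum t_j=0$. In this basis,
\[
\sum_{j,l}\big(|\rho(u)_{jl}|^2+|\rho(v)_{jl}|^2\big)(t_j-t_l)^2\leq16\eps\sum_jt_j^2 .
\]
After symmetrization, the weights are twice a symmetric stochastic matrix. Cheeger's inequality for Markov chains gives a coordinate projection $P$, of rank $1\leq k\leq n/2$, which is moved by at most $\delta\sqrt k$ in $\|\cdot\|_2$ under both $\Ad u$ and $\Ad v$. Here $\delta=C\eps^{1/4}$.

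The Grassmannian of rank $k$ projections has real dimension $d=2k(n-k)\geq n$. By Szarek's theorem \citep[Theorem 5.11]{AS}, its covering number at radius $\delta\sqrt k$ lies between $(C\delta)^{-d}$ and $(C/\delta)^d$, with $C$ universal. By homogeneity, a ball of radius $3\delta\sqrt k$ has measure at most $(C'\delta)^d$. A union bound over a net gives
\[
\operatorname{Haar}(\operatorname{gap}<2\eps)\leq\sum_{1\leq k\leq n/2}(C/\delta)^d(C'\delta)^{2d}\leq n(C''\delta)^n .
\]
This is negligible, because $\delta\to0$. With Lemma~\ref{haar}(ii), it shows that the complement of $\Gr_n$ has negligible measure.

\subsection{The flow}

On the open set $\{\operatorname{gap}>0\}$, consider the smooth vector field
\[
Y=\mathcal D^*(\mathcal D\mathcal D^*)^{-1}X=\frac18\sum_{k\geq0}\mathcal D^*\Phi^kX .
\]
Along its flow, $\dot RR^{-1}=X$. As long as the gap is at least $\eps$, we have $\|Y\|_2\leq\eta/\sqrt\eps=\eta^{3/4}=o(\eps)$. The gap is a Lipschitz function of $\rho$, with an absolute constant. So a trajectory which starts in $\Gr_n$ exists up to time $1$, keeps a gap at least $\eps$, and has length at most $\eta^{3/4}$. Along it, \eqref{smalltr} holds with $2n^{3/4}$ in place of $n^{3/4}$.

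Let $\Theta$ be the time one map. It is a diffeomorphism from a neighborhood of $\Gr_n$ onto its image, and $R\circ\Theta=e^XR$. Left translation preserves $dU$. Hence the Jacobian of $\Theta$ from $\nu_U$ to $\nu_{e^XU}$ equals its Jacobian for $d\rho$, which is $\exp\int_0^1\operatorname{div}Y\,dt$. It remains to show that $\operatorname{div}Y=o(n)$, uniformly along these trajectories.

\subsection{The divergence}

Right invariant vector fields have zero divergence. So $\operatorname{div}Y=\sum_{s\in\{a,b\}}\sum_H\langle H,\partial_{s,H}Y_s\rangle$, where $H$ runs over an orthonormal basis of $\su$.

Consider first a component $Y_s=W:=(\Ad w)X$, for a reduced word $w$. Its derivative $\partial_{s,H}W$ is a sum of at most $|w|$ terms $\pm[VHV^{-1},W]$, where $V=\rho(w')$ and $w'$ is a prefix of $w$. The central direction contributes nothing, so we may sum over an orthonormal basis of $\mathfrak u(n)$. For such a basis $\sum_HHMH=-(\tr M)I$, and therefore
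\[
\sum_H\big\langle H,[VHV^{-1},W]\big\rangle=\tr(V)\tr(V^{-1}W)-\tr(WV)\tr(V^{-1}).
\]
This vanishes if $w'=1$. If $w'\neq1$ and $|w|\leq\log^3n$, its modulus is at most $4n^{3/4}\|X\|_1$.

Each component of $\mathcal D^*\Phi^kX$ is a combination of such fields, with $|w|\leq5k+4$, whose coefficients have total absolute value at most $2$. So the terms with $k\leq\log^2n$ contribute $O(n^{3/4}\log^5n)$ to the divergence.

For larger $k$, we bound the divergence by the dimension times the norm of the derivative. By Leibniz's rule this is at most $Cn^2(k+1)(1-\eps)^{k-1}$. Since $\eps\geq(\log n)^{-1/2}$, the sum of these bounds over $k>\log^2n$ tends to zero. This completes the proof. \qed

\section{Appendix 2: Proofs of Lemma~\ref{wvn} and Lemma~\ref{pingpong}}

\subsection{Proof of Lemma~\ref{wvn}}

\textbf{Matching the eigenvalues.}
Let $r=\rank(U-U')$. Arrange the eigenangles of $U$ in a nondecreasing sequence $(\theta_j)_{j\in\mathbb Z}$ with $\theta_{j+n}=\theta_j+2\pi$. Shifting the index by one adds $2\pi$ to $\sum_{j=1}^n\theta_j$. Since $\det U=1$, we can make this sum zero. Define $(\theta'_j)$ from $U'$ in the same way.

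The number of eigenvalues of $U$ in an open arc is the number of positive eigenvalues of a matrix $\operatorname{Re}(e^{-i\alpha}U)-\cos\beta$. So the counts for $U$ and $U'$ in any arc differ by at most $2r$. It follows that there is an integer $q$ with $\theta_{j+q-2r}\leq\theta'_j\leq\theta_{j+q+2r}$ for all $j$. Summing over a period gives $|q|\leq2r$. Thus
\[
\theta_{j-4r}\leq\theta_j'\leq\theta_{j+4r}.
\]
By the Erd\H{o}s--Tur\'an inequality, consecutive $\theta_j$ differ by $O(1/\log n)$. In an eigenbasis of $U$, let $X_0=\operatorname{diag}(i(\theta'_j-\theta_j))$. Then
\[
\tr X_0=0,\qquad\|X_0\|_1\leq16\pi r,\qquad\|X_0\|\leq Cr/\log n,\qquad\|X_0\|_2^2\leq Cr^2/\log n\to0 .
\]
After conjugating the pair $(U',z')$, we may assume that $U'=e^{X_0}U$. The types of both $z$ and $z'$ with respect to $U$ then tend to $\psi_0$.

\medskip\noindent\textbf{Matching the vectors.}
Let $k$ be the size of the tuples, and let $K$ be large and fixed. Cut $\T$ into $K$ equal arcs whose endpoints are not atoms of the matrix measure of $\psi_0$. Let $P_1,\dots,P_K$ be the corresponding spectral projections of $U$; their ranks tend to infinity. The Gram matrices of $P_lz$ and $P_lz'$ have the same limit. By polar decomposition, there is a unitary $W_l$ on the range of $P_l$ with $\rank(W_l-I)\leq2k$ and $\|W_lP_lz'-P_lz\|\to0$.

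Let $V=\bigoplus_lW_l$. The matrix $VUV^*-U$ is a direct sum of $K$ blocks, each of rank at most $4k$ and norm at most $2\pi/K$. Its trace norm is $O(k)$, and its Hilbert--Schmidt norm is $O(\sqrt{k/K})$. So the principal logarithm $X=\log(VU'V^*U^{-1})$ satisfies
\[
\|X\|_1\leq C(r+k)\leq\log n,\qquad\|X\|_2\leq C\sqrt{k/K}+o(1).
\]

Join $I$ to $V$ by a path $V_t$ of unitaries commuting with all the $P_l$. The path $V_te^{tX_0}UV_t^*U^{-1}$ stays in $\SU$ and close to $I$ in operator norm. The trace of its logarithm is continuous and takes values in $2\pi i\mathbb Z$, so $\tr X=0$. All these estimates are uniform, and we conclude by letting $K\to\infty$ slowly with $n$. \qed

\subsection{Proof of Lemma~\ref{pingpong}}

We adapt the usual averaging along geodesics of a tree \citep[Section 5.2]{BO}. The Bass--Serre tree of $\Gamma$ has vertex set $\mathcal V=\Gamma/\Gamma_1\sqcup\Gamma/\Gamma_2$, with $\gamma\Gamma_1$ adjacent to $\gamma\Gamma_2$. Attach projections to its oriented edges by
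\[
Q_{\gamma\Gamma_1\to\gamma\Gamma_2}=\pi(\gamma)Q\pi(\gamma)^{-1},\qquad Q_{v\to u}=1-Q_{u\to v}.
\]
This is well defined because $Q$ commutes with $\pi(\Gamma_0)$. By assumption, the projections of the edges leaving a vertex $u$ are mutually orthogonal. Put $Q_u=1-\sum_vQ_{u\to v}$. Then
\begin{equation}\label{nest}
Q_{u\to v}=Q_v+\sum_{v'\neq u}Q_{v\to v'} .
\end{equation}
Iterating this identity shows that all these projections commute.

Fix a vertex $o$ and an integer $r\geq1$. Define
\[
\Pi_u^{o,r}=\begin{cases}Q_u&\text{if }d(o,u)<r,\\ Q_{u^-\to u}&\text{if }d(o,u)=r,\\0&\text{if }d(o,u)>r,\end{cases}
\]
where $u^-$ is the neighbor of $u$ in the direction of $o$. By \eqref{nest}, $\sum_u\Pi_u^{o,r}=1$. If $o'$ is adjacent to $o$, then $\Pi_u^{o,r+1}=\Pi_u^{o',r}$ on the range of $Q_{o\to o'}$, and $\Pi_u^{o',r+1}=\Pi_u^{o,r}$ on its orthogonal complement. So the averages $\Pi^o_u=K^{-1}\sum_{r=1}^K\Pi_u^{o,r}$ satisfy $\sum_u|\Pi_u^o-\Pi_u^{o'}|\leq2/K$. Consequently the isometries
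\[
V_o\,y=\sum_u(\Pi_u^o)^{1/2}y\otimes\delta_u
\]
satisfy $\|V_o-V_{o'}\|^2\leq2/K$.

Let $\varpi$ be the permutation representation on $\ell^2(\mathcal V)$. We have $(\pi\otimes\varpi)(\gamma)V_o=V_{\gamma o}\pi(\gamma)$. Letting $K\to\infty$, we see that every type of $\pi$ is a limit of types of
\[
\pi\otimes\varpi\cong\bigoplus_{i=1,2}\operatorname{Ind}_{\Gamma_i}^\Gamma(\pi|_{\Gamma_i}).
\]
Induction preserves temperedness, so $\pi$ is tempered. \qed

\begin{thebibliography}{99}\small

\bibitem[Arveson(1976)]{Arv} Arveson, W. (1976). \emph{An Invitation to $C^*$-Algebras}. Springer.

\bibitem[Aubrun and Szarek(2017)]{AS} Aubrun, G. and Szarek, S. (2017). \emph{Alice and Bob Meet Banach}. Amer. Math. Soc.

\bibitem[Austin(2024)]{A1} Austin, T. (2024). Entropy and determinants for unitary representations. Preprint.

\bibitem[Austin(2025)]{A2} Austin, T. (2025). Annealed almost periodic entropy. arXiv:2507.08909.

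\bibitem[Breuer et al.(2018)]{BSZ} Breuer, J., Simon, B. and Zeitouni, O. (2018). Large deviations and the Lukic conjecture. \emph{Duke Math. J.}, 167.

\bibitem[Brown et al.(2008)]{BDJ} Brown, N., Dykema, K. and Jung, K. (2008). Free entropy dimension in amalgamated free products. \emph{Proc. London Math. Soc.}, 97.

\bibitem[Brown and Ozawa(2008)]{BO} Brown, N. and Ozawa, N. (2008). \emph{$C^*$-Algebras and Finite-Dimensional Approximations}. Amer. Math. Soc.

\bibitem[Collins and Male(2014)]{CM} Collins, B. and Male, C. (2014). The strong asymptotic freeness of Haar and deterministic matrices. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 47.

\bibitem[Dahlqvist(2026)]{Dahl} Dahlqvist, A. (2026). Large $N$ limit of Wilson loops on orientable closed surfaces in the light of Koike--Schur--Weyl duality and spin networks. arXiv:2603.11374.

\bibitem[Dembo and Zeitouni(1998)]{DZ} Dembo, A. and Zeitouni, O. (1998). \emph{Large Deviations Techniques and Applications}. Springer, second edition.

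\bibitem[Gamboa et al.(2016)]{GNR} Gamboa, F., Nagel, J. and Rouault, A. (2016). Sum rules via large deviations. \emph{J. Funct. Anal.}, 270.

\bibitem[Gamboa et al.(2020)]{GNR2} Gamboa, F., Nagel, J. and Rouault, A. (2020). Sum rules via large deviations: extension to polynomial potentials and the multi-cut regime. arXiv:2004.13566.

\bibitem[Gamboa and Rouault(2010)]{GR} Gamboa, F. and Rouault, A. (2010). Canonical moments and random spectral measures. \emph{J. Theoret. Probab.}, 23.

\bibitem[Guionnet et al.(2026)]{GHR} Guionnet, A., Husson, J. and Reker, J. (2026). Large deviations for the largest eigenvalue of a polynomial in Gaussian matrices. arXiv:2610.25353.

\bibitem[Guralnick et al.(2012)]{GLM} Guralnick, R., Larsen, M. and Manack, C. (2012). Low degree representations of simple Lie groups. \emph{Proc. Amer. Math. Soc.}, 140.

\bibitem[Hastings(2007)]{Has} Hastings, M. B. (2007). Random unitaries give quantum expanders. \emph{Phys. Rev. A}, 76.

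\bibitem[Killip and Nenciu(2004)]{KN} Killip, R. and Nenciu, I. (2004). Matrix models for circular ensembles. \emph{Int. Math. Res. Not.}, no.~50.

\bibitem[Killip and Simon(2003)]{KS} Killip, R. and Simon, B. (2003). Sum rules for Jacobi matrices and their applications to spectral theory. \emph{Ann. of Math.}, 158.

\bibitem[Magee(2021)]{Magee} Magee, M. (2021). Random unitary representations of surface groups II: the large $n$ limit. arXiv:2101.03224.

\bibitem[Meckes(2019)]{Meckes} Meckes, E. (2019). \emph{The Random Matrix Theory of the Classical Compact Groups}. Cambridge University Press.

\bibitem[Sengupta(2003)]{Sen} Sengupta, A. (2003). The volume measure for flat connections as limit of the Yang--Mills measure. \emph{J. Geom. Phys.}, 47.

\bibitem[Voiculescu et al.(1992)]{VDN} Voiculescu, D., Dykema, K. and Nica, A. (1992). \emph{Free Random Variables}. Amer. Math. Soc.

\bibitem[Witten(1991)]{Witten} Witten, E. (1991). On quantum gauge theories in two dimensions. \emph{Comm. Math. Phys.}, 141.

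\end{thebibliography}
\end{document}
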